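\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\Qb{\overline{\mathbb Q}}
\def\Qpb{\overline{\mathbb Q}_p}
\def\cO{\mathcal O}
\def\cL{\mathcal L}
\def\cT{\mathcal T}
\def\cJ{\mathcal J}
\def\cP{\mathcal P}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\trdeg}{trdeg}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Algebraic independence and $p$-adic Gamma values]{Algebraic independence concerning $p$-adic Gamma values and hypergeometric series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
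Let $n\in\{3,4\}$, let $p$ be an odd prime with $p\equiv-1\pmod n$, and let $z\in p\Z_p$ be a nonzero algebraic number. We prove that the $p$-adic numbers
$$
\Gamma_p\Big(\frac1n\Big)\quad\text{and}\quad
{}_2F_1\bigg[\begin{matrix}\frac12&\frac1n\\&1+\frac1n\end{matrix}\bigg|\,z\bigg]
+\sqrt p\;{}_2F_1\bigg[\begin{matrix}\frac12&1-\frac1n\\&2-\frac1n\end{matrix}\bigg|\,z\bigg]
$$
are algebraically independent. This follows from a $p$-adic analogue of a theorem of Chudnovsky, which we establish for every simple abelian variety with good reduction. If an endomorphism of the reduction does not lift up to isogeny, then its matrix on de Rham cohomology and the $p$-adic integrals of the first and second kind at any algebraic point of infinite order generate a field of transcendence degree at least two. In the proof, the tube around an abelian subvariety of the special fibre takes the place of the complex period lattice.
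\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and an embedding $\Qb\subset\Qpb$. With $(x)_k=x(x+1)\cdots(x+k-1)$, we write
$$
{}_nF_{n-1}\bigg[\begin{matrix}x_1&x_2&\ldots&x_n\\&y_1&\ldots&y_{n-1}\end{matrix}\bigg|\,z\bigg]
=\sum_{k\ge0}\frac{(x_1)_k\cdots(x_n)_k}{(y_1)_k\cdots(y_{n-1})_k}\cdot\frac{z^k}{k!}.
$$
Infinite sums are taken $p$-adically, and a subscript $m$ means that the sum stops at $k=m$. Morita's Gamma function $\Gamma_p$ is the continuous function on $\Z_p$ whose value at a positive integer $m$ is $(-1)^m\prod_{0<j<m,\ p\nmid j}j$.

Values of $\Gamma_p$ at rational points are the usual constants in supercongruences. Confirming a conjecture of Deines, Fuselier, Long, Swisher and Tu \cite{DFLST}, Wang and Pan \cite{WP} showed that
$$
{}_nF_{n-1}\bigg[\begin{matrix}\frac{n-1}n&\frac{n-1}n&\ldots&\frac{n-1}n\\&1&\ldots&1\end{matrix}\bigg|\,1\bigg]_{p-1}\equiv-\Gamma_p\Big(\frac1n\Big)^n\pmod{p^3}
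$$
for $n\ge3$ and $p\equiv1\pmod n$. For these primes the right-hand side is algebraic, by the Gross--Koblitz formula \cite{GK}. The same constants also occur at other primes. For instance, Long and Ramakrishna \cite{LR} obtained
$$
{}_3F_2\bigg[\begin{matrix}\frac12&\frac12&\frac12\\&1&1\end{matrix}\bigg|\,1\bigg]_{p-1}\equiv-\frac{p^2}{16}\,\Gamma_p\Big(\frac14\Big)^4\pmod{p^3}
$$
for $p>3$ with $p\equiv3\pmod4$. It is natural to ask which exact relations can hold between such constants and values of hypergeometric series.

The constants are $p$-adic periods in the sense of Andr\'e \cite{An}. Ancona and Fr\u{a}\c{t}il\u{a} \cite{AF} have formulated an analogue of Grothendieck's period conjecture for these periods. In the function field setting, the algebraic relations among the arithmetic $v$-adic Gamma values were studied by Chang, Wei and Yu \cite{CWY}. For $|z|_p<1$ put
$$
u_n(z)={}_2F_1\bigg[\begin{matrix}\frac12&\frac1n\\&1+\frac1n\end{matrix}\bigg|\,z\bigg],\qquad
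v_n(z)={}_2F_1\bigg[\begin{matrix}\frac12&1-\frac1n\\&2-\frac1n\end{matrix}\bigg|\,z\bigg].
$$
The dimension count of \cite{AF}, applied to an elliptic curve with a marked point, suggests the following.

\begin{conjecture}\label{conj}
Let $n\in\{3,4\}$, let $p\equiv-1\pmod n$ be an odd prime, and let $z\in\Qb$ with $0<|z|_p\le1/p$. Then $\Gamma_p(1/n)$, $u_n(z)$ and $v_n(z)$ are algebraically independent.
\end{conjecture}

Our model is a theorem of Chudnovsky \cite[Chapter 7]{Ch}. Let $\wp$ have algebraic invariants, let $\omega\ne0$ be a period with quasi-period $\eta$, and let $u$ be a non-torsion point with $\wp(u)$ algebraic. Then $\eta/\omega$ and $\zeta(u)-(\eta/\omega)u$ are algebraically independent. Far stronger results on complex periods have recently been announced (see \cite{Wa} and its references); we do not use them. Chudnovsky's proof depends on the period lattice, which a curve with good reduction does not have $p$-adically. The classical $p$-adic methods, such as those of Adams \cite{Ad} and Bertrand \cite{Be}, work on a small disc. They apply to $p$-adic logarithms, but they do not see the Frobenius matrix.

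Let $A$ be an abelian variety over $\Qb$ with good reduction $\widetilde A$ at the chosen place, and put $H(A)=H^1_{\rm dR}(A/\Qb)$. The space $H(A)\otimes\Qpb$ is the first rigid (or crystalline) cohomology group of $\widetilde A$; see \cite{Ber}. So each $\phi\in\End(\widetilde A)$ acts on it. By \emph{the matrix of $\phi$} we mean the matrix of $\phi^*$ in a basis of $H(A)$. We call $\phi$ \emph{liftable} if a nonzero integer multiple of $\phi$ is the reduction of an endomorphism of $A$.

Let $A^\natural$ be the universal vector extension of $A$. Its space of invariant differentials is $H(A)$; see \cite{MM}. For $P\in A(\Qb)$ and $\eta\in H(A)$, choose $P^\natural\in A^\natural(\Qb)$ above $P$ and put
$$
I_\eta(P)=\langle\eta,\log P^\natural\rangle\in\Qpb,
$$
where $\log$ is the $p$-adic logarithm of $A^\natural(\Qpb)$. Modulo $\Qb$ this number does not depend on $P^\natural$. It is Coleman's integral \cite{Co} from $0$ to $P$ of a differential of the second kind in the class $\eta$.

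\begin{theorem}\label{main}
Let $A$ be a simple abelian variety over $\Qb$ with good reduction.

{\rm(i)} If $\phi\in\End(\widetilde A)$ is not liftable and $P\in A(\Qb)$ has infinite order, then the entries of the matrix of $\phi$ and the numbers $I_\eta(P)$, $\eta\in H(A)$, generate a field of transcendence degree at least $2$.

{\rm(ii)} If all endomorphisms of $\widetilde A$ are liftable and $P_1,P_2\in A(\Qb)$ are linearly independent over $\End(A)$, then the numbers $I_\eta(P_1)$, $I_\eta(P_2)$, $\eta\in H(A)$, generate a field of transcendence degree at least $2$.
\end{theorem}

Part (i) is the main assertion. It applies to the Frobenius endomorphism of every elliptic curve over $\Q$ at every prime of good reduction, except the ordinary primes of curves with complex multiplication. Part (ii) treats the remaining abelian varieties and needs only the classical local form of the argument.

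\begin{theorem}\label{main2}
Let $n$, $p$, $z$ be as in Conjecture \ref{conj}, and let $\mathbb K$ be the algebraic closure of $\Q(\Gamma_p(1/n))$ in $\Qpb$. Then
$$
\Gamma_p\Big(\frac1n\Big)\quad\text{and}\quad u_n(z)+\alpha\,v_n(z)
$$
are algebraically independent for every $\alpha\in\mathbb K$, with at most one exception. If $z\in\Q_p$, they are algebraically independent for every $\alpha\in\mathbb K\setminus\Q_p$.
\end{theorem}

This falls short of Conjecture \ref{conj}. We obtain two algebraically independent numbers where three are expected, and we cannot exclude the one exceptional $\alpha$.

The idea is as follows. A de Rham class that vanishes on an abelian subvariety $B$ of the special fibre has a single-valued primitive on the whole tube around $B$. Since $B$ is proper and has trivial normal bundle, the tube carries far fewer functions modulo $p^k$ than a polydisc does. For the graph of Frobenius this tube is the first $p$-jet space of Buium \cite{Bu}, and our use of multiplication by $p$ on its special fibre goes back to Raynaud \cite{Ra}. The other tools are classical: Waldschmidt's construction of auxiliary functions \cite{Wal}, Baker's use of the addition law \cite{Ba}, Philippon's zero estimate \cite{Ph} and Gelfond's criterion.

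Section 2 contains the transcendence argument, in the form of one proposition. Theorem \ref{main} is deduced from it in Section 3, and Theorem \ref{main2} in Section 4.

\section{An auxiliary result}

If $Y$ is a quotient of an abelian variety $X$, we regard $H(Y)$ as a subspace of $H(X)$, and we write $\Sigma_Y$ for the image in $Y$ of a subgroup $\Sigma$ of $X$.

\begin{proposition}\label{prop}
Let $X$ be an abelian variety of dimension $d$ over $\Qb$ with good reduction, and let $0\ne h\in\End(\widetilde X)$. Put $c=\dim h(\widetilde X)$, and let $N\subset H(X)\otimes\Qpb$ be the image of $h^*$, so that $\dim N=2c$. Let $\Sigma\subset X(\Qb)$ be a finitely generated subgroup of rank $\rho\ge0$. Assume that
\begin{equation}\label{stable}
\dim\big(N\cap(H(Y)\otimes\Qpb)\big)\le\frac{2c}d\dim Y,\qquad \rank\Sigma_Y\ge\frac\rho d\dim Y
\end{equation}
for every quotient abelian variety $Y$ of $X$. Let $F$ be the field generated over $\Qb$ by the entries of the matrix of $h$ and the numbers $I_\eta(Q)$, where $\eta\in H(X)$ and $Q\in\Sigma$. If $t\in\{0,1\}$ and
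\begin{equation}\label{numer}
(2-t)(2d+\rho)>4c,
\end{equation}
then $\trdeg F>t$.
\end{proposition}

We fix some notation and then prove four lemmas. Choose a number field $K$ over which $X$, the points of $\Sigma$, a basis $\eta_1,\ldots,\eta_{2d}$ of $H(X)$ and a basis $\partial_1,\ldots,\partial_d$ of invariant vector fields on $X$ are defined. Take a very ample line bundle $\cL$ on $X$ and a section $\sigma$ with $\sigma(0)\ne0$, both over $K$. The open set $U=\{\sigma\ne0\}$ is affine. Let $x_1,\ldots,x_\nu$ generate $K[U]$, with $x_1,\ldots,x_d$ algebraically independent.

Since $U$ is affine, $X^\natural\to X$ has a section $s$ over $U$, defined over $K$, with $s(0)=0$. Put
$$
\ell_j(Q)=\langle\eta_j,\log s(Q)\rangle\qquad(Q\in U(\Qpb)).
$$
These functions are locally analytic and $d\ell_j=s^*\eta_j$, so $\partial_i\ell_j\in K[U]$. The logarithm is the identity on the vector group $V=\ker(X^\natural\to X)$. Therefore
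\begin{equation}\label{addition}
\ell_j(Q+Z)=\ell_j(Q)+\ell_j(Z)+r_j(Q,Z),
\end{equation}
where $r_j(Q,Z)=\langle\eta_j,s(Q+Z)-s(Q)-s(Z)\rangle$ is a regular function over $K$ on
$$
\mathcal U=\{(Q,Z)\in U\times U:\ Q+Z\in U\}.
$$
Choose a basis $\xi_i=\sum_j\lambda_{ij}\eta_j$ $(1\le i\le2c)$ of $N$ with $\lambda_{ij}\in F$, and put
$$
f_i=\sum_j\lambda_{ij}\ell_j,\qquad g=d+2c.
$$
To a polynomial $\cP$ in $g$ variables we attach the function
$$
\Phi_\cP=\cP(x_1,\ldots,x_d,f_1,\ldots,f_{2c}).
$$

Let $L$ be a finite extension of $\Q_p$ containing $K$ and the $\lambda_{ij}$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. We take $L$ so large that $X_L$ extends to an abelian scheme $\mathcal X$ over $\cO$ and $h$ is defined over $\F$. Let $\mathcal V_D$ be the group of polynomials over $\cO$ in $g$ variables, of degree less than $D$ in each variable. The letter $C$ and all implied constants denote positive numbers that depend only on the fixed data.

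The first lemma is the only place where the special fibre is used. The trivial bound for the logarithm of the index below is $Ck^{d+1}$.

\begin{lemma}\label{tube}
There is a closed polydisc $\Delta\subset U^{\rm an}$ around $0$, which is a subgroup and on which the $\ell_j$ are analytic, with the following property. For all integers $k\ge D\ge1$, the polynomials $\cP\in\mathcal V_D$ with
$$
\sup_\Delta|\Phi_\cP|_p\le p^{-k}
$$
form a subgroup of index at most $\exp(CD^{d-c}k^{c+1})$.
\end{lemma}

\begin{proof}
Let $B$ be the reduced identity component of $\ker h$, an abelian variety of dimension $d-c$. Let $]B[\,\subset X_L^{\rm an}$ be its tube, the set of points whose reduction lies in $B$.

We first continue the germs of the $f_i$ at $0$ to $]B[$. As $B$ is proper, $H^1_{\rm rig}(B/L)$ is the first de Rham cohomology group of $]B[$, and the map from $H^1_{\rm rig}(\mathcal X_\F/L)=H^1_{\rm dR}(X_L)$ to it is restriction \cite[\S1]{Ber}. Since $h$ vanishes on $B$, each $\xi_i$ restricts to zero.

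Take a finite affine cover $U_0=U,U_1,\ldots$ of $X_L$. Represent $\xi_i$ by a \v Cech--de Rham cocycle $(\omega_\alpha,\varphi_{\alpha\beta})$, where $\omega_\alpha-\omega_\beta=d\varphi_{\alpha\beta}$ and $\omega_0=s^*\xi_i$. In degree one, \v Cech cohomology injects into hypercohomology. Hence there are analytic functions $F_\alpha$ on $]B[\,\cap U_\alpha^{\rm an}$ with
$$
dF_\alpha=\omega_\alpha,\qquad F_\alpha-F_\beta=\varphi_{\alpha\beta}.
$$
After adding the same constant to all of them, we have $F_0=f_i$ near $0$. For large $m$, each $\sigma^m\varphi_{0\alpha}$ is regular on $U_\alpha$. The sections $\sigma^m(F_\alpha+\varphi_{0\alpha})$ then glue to an analytic section of $\cL^m$ on $]B[$, which we denote by $\sigma^mf_i$. We fix $m$ so that this holds for all $i$ and so that the $\sigma^mx_i$ are regular on $X$.

Next we choose a model of a smaller tube. Let $\cT\to\mathcal X$ be the dilatation along $B$. If $B$ is locally cut out by $\varpi,y_1,\ldots,y_c$, then $\cT$ is obtained by adjoining the functions $y_i/\varpi$. It is a smooth commutative group scheme over $\cO$ with generic fibre $X_L$ \cite[\S3.2]{BLR}, and $\cT_\F\to B$ is a surjective homomorphism whose fibres are affine spaces of dimension $c$. Its kernel is thus unipotent, and is killed by $p^c$. So multiplication by $p^c$ on $\cT_\F$ factors through $B$, and
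$$
B'=p^c\,\cT_\F
$$
is an abelian subvariety of $\cT_\F$ of dimension $d-c$.

Let $\cJ$ be the ideal of $B'$ in $\cT$. Both schemes are regular, so $\cJ^i/\cJ^{i+1}$ is the $i$-th symmetric power of $\cJ/\cJ^2$. The conormal bundle of the smooth subgroup $B'$ of $\cT_\F$ is trivial. This gives an exact sequence
$$
0\longrightarrow\cO_{B'}\cdot\varpi\longrightarrow\cJ/\cJ^2\longrightarrow\cO_{B'}^{\,c}\longrightarrow0.
$$
Hence $\cO_\cT/\cJ^j$ has a filtration with $\binom{j+c}{c+1}$ successive quotients, all isomorphic to $\cO_{B'}$. Extend $\cL$ to $\mathcal X$ and pull it back to $\cT$. Since $B'$ is projective, $\dim_\F H^0(B',\cL^{mgD})=O(D^{d-c})$, and so
\begin{equation}\label{count}
\log\#H^0\big(\cT,\cL^{mgD}\otimes\cO_\cT/\cJ^j\big)=O(D^{d-c}j^{c+1}).
\end{equation}

The generic fibre of the $p$-adic completion $\widehat\cT$ is a quasi-compact open subset of $]B[$. Thus there is an integer $a$ such that, with $\sigma_0=p^a\sigma^m$, the sections $\sigma_0$, $\sigma_0x_i$ and $\sigma_0f_i$ all lie in $H^0(\widehat\cT,\cL^m)$. We obtain a homomorphism
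\begin{equation}\label{reduce}
\mathcal V_D\longrightarrow H^0\big(\cT,\cL^{mgD}\otimes\cO_\cT/\cJ^j\big),\qquad \cP\longmapsto\sigma_0^{gD}\Phi_\cP.
\end{equation}

Finally, write the completed local ring of $\cT$ at the origin of $\cT_\F$ as $\cO[[w_1,\ldots,w_d]]$, with $w=0$ the zero section, and trivialize $\cL$ over it. Let $\Delta$ be a polydisc $\max|w_i|_p\le|p|_p^{a'}$. If $a'\ge1$ is large, then $|\sigma_0|_p$ is a positive constant on $\Delta$, the $\ell_j$ are analytic on $\Delta$, and the continuations of the $f_i$ agree with the $f_i$ there. As $B'$ contains the origin, $\cJ\subset(\varpi,w_1,\ldots,w_d)$. So every $\cP$ in the kernel of \eqref{reduce} satisfies
$$
\sup_\Delta|\Phi_\cP|_p\le|\varpi|_p^{\,j}\,C^D.
$$
This is at most $p^{-k}$ when $j$ is a suitable constant multiple of $k$. Now \eqref{count} gives the lemma.
\end{proof}

The group $\Delta(L)$ has finite index in the compact group $X(L)$. Passing to a subgroup of finite index does not affect \eqref{stable}, so we may assume that $\Sigma$ is free and contained in $\Delta$. Let $P_1,\ldots,P_\rho$ be a basis, and put
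$$
\Sigma(S)=\{s_1P_1+\cdots+s_\rho P_\rho:\ s_l\in\Z,\ 0\le s_l\le S\}.
$$
Fix a real number $\beta$ with
\begin{equation}\label{beta}
0<\beta<\frac{2d+\rho}{2c}.
\end{equation}
For a large integer $S$, set
$$
D=\lfloor S^\beta\rfloor,\qquad T=DS^2.
$$

\begin{lemma}\label{zero}
Let $S$ be large and $0\ne\cP\in\mathcal V_D$. Then $\partial^\tau\Phi_\cP(Q)\ne0$ for some $Q\in\Sigma(gS)$ and some multi-index $\tau$ with $|\tau|\le gT$.
\end{lemma}

\begin{proof}
We use the following consequence of Philippon's theorem \cite[Th\'eor\`eme 2.1]{Ph}. Let $G$ be a connected commutative algebraic group of dimension $g$ over $\C_p$, with a fixed projective embedding. Let $W\subset\Lie G$ be a subspace and let $\mathcal S\subset G$ be a finite set containing $0$. Suppose that a form of degree $D'$, not identically zero on $G$, vanishes to order greater than $gT$ along $W$ at every sum of $g$ elements of $\mathcal S$. Then there is a connected algebraic subgroup $G'\ne G$ with
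\begin{equation}\label{phil}
T^{\,l}\cdot\#\big((\mathcal S+G')/G'\big)\le C\,{D'}^{\,\dim G/G'},
\end{equation}
where $l$ is the dimension of the image of $W$ in $\Lie(G/G')$, and $C$ depends only on the embedded group.

Define $\pi:\Lie X^\natural\to\C_p^{2c}$ by $\pi=(\xi_1,\ldots,\xi_{2c})$, and put
$$
G=\big(X^\natural\times\mathbb G_a^{2c}\big)\big/\{(v,\pi v):\ v\in V\}.
$$
This is an extension of $X$ by $\mathbb G_a^{2c}$. For $Q\in X(\Qpb)$, the class $\psi(Q)$ of $(Q^\natural,\pi\log Q^\natural)$ does not depend on the lift $Q^\natural$. So $\psi$ is a locally analytic homomorphism which splits $G\to X$. Let $W=d\psi(\Lie X)$. The section $s$ identifies the part of $G$ above $U$ with $U\times\mathbb A^{2c}$. If $y_1,\ldots,y_{2c}$ are the coordinates on the second factor, then $y_i\circ\psi=f_i$.

Suppose that the lemma fails. Then the nonzero regular function $\cP(x_1,\ldots,x_d,y_1,\ldots,y_{2c})$ on $U\times\mathbb A^{2c}$ vanishes to order greater than $gT$ along $W$ on $\psi(\Sigma(gS))$. Write the $x_i$ and $y_i$ as quotients of fixed forms and clear denominators. This gives a form of degree $O(D)$ with at least the same vanishing. Hence \eqref{phil} holds with $\mathcal S=\psi(\Sigma(S))$ and $D'=O(D)$.

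Let $Y$ be the quotient of $X$ by the image of $G'$. It is defined over $\Qb$, and $G/G'$ is an extension of $Y$ by a vector group. Put $a=\dim Y$ and $m=\dim G/G'\ge1$. Since $W$ maps onto $\Lie X$, we have $l\ge a$. By \eqref{stable}, the cardinality in \eqref{phil} is at least $S^{\rho a/d}$.

The invariant differentials on $G$ that vanish on $W$ have the basis $dy_i-\xi_i$. Taking de Rham classes maps their span isomorphically onto $N\otimes\C_p$, inside $H^1_{\rm dR}(G)=H(X)\otimes\C_p$. Those which come from $G/G'$ form a subspace of dimension $m-l$, and their classes lie in $H^1_{\rm dR}(G/G')=H(Y)\otimes\C_p$. So \eqref{stable} gives $m-l\le2ca/d$. As $T=DS^2$, inequality \eqref{phil} now yields
$$
S^{2l+\rho a/d}\le CD^{m-l}\le CS^{2c\beta a/d}.
$$
If $a>0$, this contradicts \eqref{beta} for large $S$, because $l\ge a$. If $a=0$, then $l=m\ge1$ and we get $S^2\le C$, which is also false for large $S$.
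\end{proof}

Say that a family of elements of $K$ has \emph{size} at most $w$ if it has a common denominator at most $e^w$ and all complex conjugates of its members have absolute value at most $e^w$.

\begin{lemma}\label{height}
Let $\theta\in\cO$. Suppose that every coefficient of $\cP\in\mathcal V_D$ has the form $\sum_{0\le i<D}a_i\theta^i$ with $a_i\in\Z$ and $|a_i|\le e^T$. Let $Q\in\Sigma(gS)$ and $|\tau|\le gT$, and suppose that all derivatives of $\Phi_\cP$ of order less than $|\tau|$ vanish at $Q$. Then $\partial^\tau\Phi_\cP(Q)$ is a polynomial of degree $O(D)$ in the numbers
\begin{equation}\label{gens}
\theta,\qquad\lambda_{ij},\qquad\ell_j(P_l),
\end{equation}
with coefficients in $K$ of size $O(T\log T)$.
\end{lemma}

\begin{proof}
Write $Q=\sum s_lP_l$. By \eqref{addition},
$$
\ell_j(Q)=\sum_ls_l\ell_j(P_l)+\epsilon_j(Q)\quad\text{with }\epsilon_j(Q)\in K.
$$
The $x_i(Q)$ have logarithmic height $O(S^2)$, since heights on $X$ grow quadratically. So do the $\epsilon_j(Q)$. Indeed,
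$$
\epsilon_j(Q'+Q'')=\epsilon_j(Q')+\epsilon_j(Q'')+r_j(Q',Q'')\qquad(Q',Q''\in\Sigma).
$$
Writing $Q=2Q'+Q''$ with $Q''\in\Sigma(1)$, we see that the height of $\epsilon_j(Q)$ exceeds that of $\epsilon_j(Q')$ by $O(1+\max s_l^2)$, and iteration gives the claim.

In the affine variety $U\times U$, the closed set $U\times\{0\}$ is disjoint from the complement of $\mathcal U$. So there is $\delta\in K[U\times U]$ which equals $1$ on the former and vanishes on the latter. After replacing $\delta$ by a power, the functions $\delta(Q,Z)x_i(Q+Z)$ and $\delta(Q,Z)r_j(Q,Z)$ lie in $K[U\times U]$. Put
$$
\Psi(Z)=\delta(Q,Z)^{gD}\,\Phi_\cP(Q+Z).
$$
By Leibniz's rule and our hypothesis, $\partial^\tau\Psi(0)=\partial^\tau\Phi_\cP(Q)$.

By \eqref{addition}, $\Psi$ is a polynomial of degree $O(D)$ in $\theta$, $\lambda_{ij}$, $x_i(Q)$, $\ell_j(Q)$, $x_i(Z)$ and $\ell_j(Z)$, with coefficients in $K$ of size $O(T)$. The derivatives of the $x_i(Z)$ and $\ell_j(Z)$ are fixed polynomials in the $x_i(Z)$. Thus each differentiation in $Z$ raises the degree in the $x_i(Z)$ by $O(1)$ and the size by $O(\log T)$, and raises no other degree. Setting $Z=0$, we find that $\partial^\tau\Psi(0)$ is a polynomial of degree $O(D)$ in $\theta$, $\lambda_{ij}$, $x_i(Q)$ and $\ell_j(Q)$, with coefficients of size $O(T\log T)$. Substituting the values of $s_l$, $x_i(Q)$ and $\epsilon_j(Q)$ adds $O(DS^2)=O(T)$ to the size.
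\end{proof}

The last lemma is a $p$-adic form of Gelfond's criterion (compare \cite{Ad}), with the usual proof. We write $M(R)$ for the Mahler measure of a polynomial $R$.

\begin{lemma}\label{gelfond}
Let $\theta\in\Qpb$ with $|\theta|_p\le1$, and let $0<\mu\le\mu'$ and $\varepsilon>0$. Suppose that for every large integer $S$ there is a nonzero polynomial $R_S$ over $\Z$ with
$$
\deg R_S\le S^\mu,\qquad\log M(R_S)\le S^{\mu'},\qquad\log|R_S(\theta)|_p\le-S^{\mu+\mu'+\varepsilon}.
$$
Then $\theta$ is algebraic.
\end{lemma}

\begin{proof}
The quantity $w_S(R)=S^{\mu'}\deg R+S^\mu\log M(R)$ is additive on products, and $w_S(R_S)\le2S^{\mu+\mu'}$. So $R_S$ has an irreducible factor $Q_S$ over $\Z$ with
\begin{equation}\label{factor}
\log|Q_S(\theta)|_p\le-\tfrac12S^\varepsilon w_S(Q_S).
\end{equation}
For large $S$ this factor is not constant. Let $r$ be the resultant of $Q_S$ and $Q_{S+1}$, and let $w$ be the smaller of $w_S(Q_S)$ and $w_{S+1}(Q_{S+1})$. We have
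$$
|r|\le2^{\deg Q_S\deg Q_{S+1}}M(Q_S)^{\deg Q_{S+1}}M(Q_{S+1})^{\deg Q_S}\le e^{Cw}.
$$
Since $r$ is a combination of $Q_S$ and $Q_{S+1}$ with integer polynomials as coefficients, we also have $|r|_p\le\exp(-S^\varepsilon w/2)$. Hence $r=0$, and $Q_{S+1}=\pm Q_S$, for all large $S$. By \eqref{factor}, this fixed polynomial vanishes at $\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Suppose that $\trdeg F\le t$. If $t=0$, put $\theta=0$. If $t=1$, choose a transcendental $\theta\in\Qpb$ with $|\theta|_p\le1$ such that all elements of $F$ are algebraic over $\Q(\theta)$. We take the field $L$ above to contain $\theta$.

By \eqref{numer}, we can choose $\beta$ in \eqref{beta} with $\beta(2-t)>2$. This inequality is equivalent to $(2c+t)\beta>2c+(c+1)t\beta$. So there is $\kappa$ with
\begin{equation}\label{kappa}
\kappa>t\beta,\qquad(2c+t)\beta>2c+(c+1)\kappa.
\end{equation}
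Put $k=\lfloor TS^\kappa\rfloor$.

Consider the polynomials in $\mathcal V_D$ all of whose coefficients have the form $\sum_{0\le i<D^t}a_i\theta^i$, with integers $0\le a_i\le e^T$. There are at least $\exp(TD^{d+2c+t})$ of them. By \eqref{kappa},
$$
\frac{TD^{d+2c+t}}{D^{d-c}k^{c+1}}\ge\frac{D^{2c+t}}{S^{2c+(c+1)\kappa}}\longrightarrow\infty\qquad(S\to\infty).
$$
So for large $S$, two of them lie in the same coset of the subgroup in Lemma \ref{tube}. Their difference $\cP$ is nonzero, has coefficients as in Lemma \ref{height}, and satisfies $\sup_\Delta|\Phi_\cP|_p\le p^{-k}$.

By Lemma \ref{zero}, there are $Q\in\Sigma(gS)$ and $|\tau|\le gT$ with
$$
\gamma=\partial^\tau\Phi_\cP(Q)\ne0.
$$
Choose them with $|\tau|$ minimal, so that Lemma \ref{height} applies. The $\partial_i$ are bounded operators on the analytic functions on $\Delta$, and $Q\in\Delta$. Hence $|\gamma|_p\le C^Tp^{-k}\le p^{-k/2}$ for large $S$.

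The field $F_0$ generated over $K$ by the numbers \eqref{gens} is a finite extension of $\Q(\theta)$. Choose $0\ne q\in\Z[\theta]$ whose products with these numbers are integral over $\Z[\theta]$. Multiply $\gamma$ by $q^{O(D)}$ and by the common denominator from Lemma \ref{height}. The product $\gamma'$ is a polynomial of degree $O(D)$ in fixed elements integral over $\Z[\theta]$, and its coefficients are integers of $K$ of size $O(T\log T)$. Its norm from $F_0$ to $\Q(\theta)$ is a nonzero element $R_S(\theta)$ of $\Z[\theta]$. All conjugates of $\gamma'$ have $p$-adic absolute value at most $1$, so
\begin{equation}\label{small}
|R_S(\theta)|_p\le p^{-k/2}.
\end{equation}

If $t=0$, then $R_S(\theta)$ is a nonzero integer of absolute value $e^{O(T\log T)}$. This contradicts \eqref{small}, since $\kappa>0$.

If $t=1$, specialize $\theta$ to a complex number $w$, and extend this specialization to the integral closure of $\Z[\theta]$ in a normal closure of $F_0$. A fixed integral element goes to a number of absolute value at most $C(1+|w|)^C$. Therefore
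$$
|R_S(w)|\le e^{O(T\log T)}(1+|w|)^{O(D)}\qquad(w\in\C).
$$
It follows that $\deg R_S=O(S^\beta)$ and $\log M(R_S)=O(S^{\beta+2}\log S)$. On the other hand, $k$ has the order of magnitude $S^{\beta+2+\kappa}$, and $\kappa>\beta$. So Lemma \ref{gelfond} applies with $\varepsilon=(\kappa-\beta)/4$, $\mu=\beta+\varepsilon$ and $\mu'=\beta+2+\varepsilon$. It shows that $\theta$ is algebraic, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}

We begin with (i). Let $F$ be the field generated over $\Qb$ by the entries of the matrix of $\phi$ and the numbers $I_\eta(P)$. For $\alpha,\alpha'\in\End(A)$, not both zero, consider
$$
h_{\alpha,\alpha'}=\alpha+\alpha'\phi\in\End(\widetilde A).
$$
Its matrix has entries in $F$. Moreover $h_{\alpha,\alpha'}\ne0$. Otherwise $\alpha'\ne0$, so $\alpha'$ is an isogeny because $A$ is simple, and $\phi=-{\alpha'}^{-1}\alpha$ is liftable. We distinguish two cases.

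\emph{Case 1: some $h=h_{\alpha,\alpha'}$ has image of dimension $c<\frac12\dim A$.} Apply Proposition \ref{prop} to $X=A$, this $h$, and $\Sigma=0$. Condition \eqref{stable} holds because $A$ is simple. Condition \eqref{numer} with $t=1$ reads $2\dim A>4c$, which is true. Hence $\trdeg F\ge2$.

\emph{Case 2: every $h_{\alpha,\alpha'}$ has image of dimension at least $\frac12\dim A$.} Take
$$
X=A\times A,\qquad h(Q_1,Q_2)=(0,\,Q_2-\phi Q_1),\qquad\Sigma=\Z P\times\Z P.
$$
Then $c=\dim A$, $d=2c$, $\rho=2$, and
$$
N=\{(-\phi^*\eta,\ \eta):\ \eta\in H(A)\otimes\Qpb\}.
$$
We check \eqref{stable}. It is clear when $\dim Y$ is $0$ or $d$. Up to isogeny, any other quotient is a map
$$
A\times A\longrightarrow A,\qquad(Q_1,Q_2)\longmapsto\alpha Q_1+\alpha'Q_2,
$$
with $\alpha,\alpha'$ not both zero. The pull-back $(\alpha^*\eta,{\alpha'}^*\eta)$ of a class $\eta$ lies in $N$ if and only if $h_{\alpha,\alpha'}^*\eta=0$. The space of such $\eta$ has dimension
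$$
2\dim A-2\dim h_{\alpha,\alpha'}(\widetilde A)\le\dim A=\frac{2c}d\dim Y.
$$
Also, one of $\alpha P$ and $\alpha'P$ has infinite order, so $\rank\Sigma_Y\ge1=(\rho/d)\dim Y$. Thus \eqref{stable} holds.

The field attached to these data in Proposition \ref{prop} is $F$. Since $2d+\rho=4c+2>4c$, the proposition with $t=1$ gives $\trdeg F\ge2$. This proves (i).

For (ii), recall Tate's theorem \cite{Ta} that $\End(\widetilde A)$ has rank at least $2\dim A$. By hypothesis, the same is true of $\End(A)$. Take
$$
X=A,\qquad h=1,\qquad\Sigma=\End(A)P_1+\End(A)P_2.
$$
Then $c=d$ and $\rho\ge4d$, so \eqref{numer} holds with $t=1$. Condition \eqref{stable} holds because $A$ is simple. Finally, $I_\eta(\alpha P_i)-I_{\alpha^*\eta}(P_i)$ is algebraic for $\alpha\in\End(A)$, by functoriality of $A^\natural$. So the field in Proposition \ref{prop} is generated over $\Qb$ by the $I_\eta(P_1)$ and $I_\eta(P_2)$, and (ii) follows. \qed

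\section{Proof of Theorem \ref{main2}}

Let $E$ be the smooth projective curve over $\Q$ with affine equation
$$
y^2=1-x^n
$$
and origin $O=(0,1)$. As $n\in\{3,4\}$ and $p\nmid2n$, it is an elliptic curve with good reduction at $p$. The space $H(E)$ has the basis $\omega_1,\omega_{n-1}$, where $\omega_a=x^{a-1}dx/y$. At $O$ we have
\begin{equation}\label{expand}
\omega_a=\sum_{j\ge0}b_j\,x^{a+nj}\,\frac{dx}x,\qquad b_j=\frac{(1/2)_j}{j!}=\frac1{4^j}\binom{2j}j.
\end{equation}
Let $\phi$ be the $p$-th power Frobenius endomorphism of $\widetilde E$. Its matrix is a special case of Katz's computation for Fermat curves \cite{Ka}. We include the short derivation.

\begin{lemma}\label{frob}
We have $\phi^*\omega_{n-1}=\lambda\omega_1$ and $\phi^*\omega_1=-(p/\lambda)\,\omega_{n-1}$, where
\begin{equation}\label{lambda}
\lambda=\frac{2n}{n-2}\cdot\frac{\Gamma_p(\frac12)\,\Gamma_p(1-\frac1n)}{\Gamma_p(\frac12-\frac1n)}.
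\end{equation}
Up to a nonzero algebraic factor, $\lambda$ equals $\Gamma_p(1/3)^{-3}$ if $n=3$ and $\Gamma_p(1/4)^{-2}$ if $n=4$.
\end{lemma}

\begin{proof}
Let $\iota(x,y)=(\zeta x,y)$, with $\zeta$ a primitive $n$-th root of unity. On $\widetilde E$ we have $\phi\iota=\iota^p\phi=\iota^{-1}\phi$. So $\phi^*$ interchanges the two eigenlines of $\iota^*$, which are spanned by $\omega_1$ and $\omega_{n-1}$. Since $\det\phi^*=p$, the matrix has the stated shape for some $\lambda\in\Q_p^\times$.

Restrict to the Monsky--Washnitzer cohomology of the affine open set $y\ne0$, and use the lift of Frobenius with $x\mapsto x^p$. Expanding at $O$, we see that $\omega_{n-1}(x^p)-\lambda\,\omega_1(x)$ is the differential of a power series with bounded coefficients. Let $r\ge2$ be even, and put
$$
j=\frac{p^r-1}n,\qquad j'=\frac{p^{r-1}-n+1}n.
$$
By \eqref{expand}, the coefficient of $x^{p^r}dx/x$ gives
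$$
|p\,b_{j'}-\lambda b_j|_p\le Cp^{-r}.
$$
The base $p$ digits of $j$, starting from the lowest, are alternately $p-(p+1)/n$ and $(p+1)/n-1$. Adding $j$ to itself produces exactly $r/2$ carries, so $|b_j|_p=p^{-r/2}$ by Kummer's theorem. Hence $\lambda=\lim p\,b_{j'}/b_j$ as $r\to\infty$.

We have $j=pj'+p-(p+1)/n$. So the factors divisible by $p$ in $(1/2)_j$ have product $p^{j'+1}(1/2)_{j'+1}$, and those in $j!$ have product $p^{j'}j'!$. Using $\Gamma_p(1)=-1$, we get
$$
b_j=-p\Big(j'+\frac12\Big)b_{j'}\cdot\frac{\Gamma_p(\frac12+j)}{\Gamma_p(\frac12)\,\Gamma_p(1+j)}.
$$
As $r\to\infty$, we have $j\to-1/n$ and $j'\to1/n-1$ in $\Z_p$. This proves \eqref{lambda}.

For rational $x\in\Z_p$, the reflection and duplication formulas \cite[Chapter 7, \S1]{Ro} show that $\Gamma_p(x)\Gamma_p(1-x)$ and $\Gamma_p(x)\Gamma_p(x+\frac12)/\Gamma_p(2x)$ are algebraic. The last assertion follows, using duplication at $x=1/6$ when $n=3$.
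\end{proof}

Choose $x_0\in\Qb$ with $x_0^n=z$. Let $P=(x_0,y_0)\in E(\Qb)$ be the point with $|y_0-1|_p<1$.

\begin{lemma}\label{point}
The point $P$ has infinite order, and the two numbers
$$
I_{\omega_1}(P)-x_0\,u_n(z),\qquad I_{\omega_{n-1}}(P)-\frac{x_0^{n-1}}{n-1}\,v_n(z)
$$
are algebraic.
\end{lemma}

\begin{proof}
The residue disc $\mathcal D$ of $O$ is the set of points of the formal group of $E$, with parameter $x$. By Lemma \ref{frob}, $\phi$ has trace zero, so this formal group over $\Z_p$ has height two. Thus $[p](x)=px+\cdots$, and all coefficients of degree less than $p^2$ are divisible by $p$. It follows that $|[p](x)|_p=|px|_p$ whenever $|x|_p<p^{-1/(p^2-1)}$. Since $0<|x_0|_p\le p^{-1/n}$ and $n<p^2-1$, no power of $p$ kills $P$. The formal group has no other torsion, so $P$ has infinite order.

Let $a\in\{1,n-1\}$. Choose a section $s$ of $E^\natural$ over the affine curve, defined over $\Qb$, with $s(O)=0$, and put $\ell(Q)=\langle\omega_a,\log s(Q)\rangle$. Then $d\ell=\omega_a+d\varphi$ for a regular function $\varphi$ over $\Qb$ with $\varphi(O)=0$. The function
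$$
\ell'=\sum_{j\ge0}b_j\frac{x^{a+nj}}{a+nj}+\varphi
=\frac{x^a}a\,{}_2F_1\bigg[\begin{matrix}\frac12&\frac an\\&1+\frac an\end{matrix}\bigg|\,x^n\bigg]+\varphi
$$
is analytic on $\mathcal D$ and equals $\ell$ near $O$. So it satisfies the addition formula \eqref{addition} for $\ell$ near $(O,O)$, and hence on $\mathcal D\times\mathcal D$ by analytic continuation. Therefore $\ell-\ell'$ is a homomorphism on $\mathcal D$ which vanishes near $O$. As $p^mP\to O$, we conclude that $\ell(P)=\ell'(P)$. This gives both assertions.
\end{proof}

We can now finish the proof. The map $\phi^*$ does not preserve the line of holomorphic differentials, so $\phi$ is not liftable.

First, $\Gamma_p(1/n)$ is transcendental. Indeed, a nonzero endomorphism of an elliptic curve is surjective, so we are in Case 2 of Section 3. Keep $X$ and $h$ from that case, but take $\Sigma=0$. Then \eqref{stable} still holds, and \eqref{numer} holds with $t=0$, $d=2$, $c=1$ and $\rho=0$. Proposition \ref{prop} shows that $\lambda$ is transcendental. By Lemma \ref{frob}, so is $\Gamma_p(1/n)$, and $\mathbb K$ is the algebraic closure of $\Q(\lambda)$.

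Next, Theorem \ref{main}(i) and Lemmas \ref{frob} and \ref{point} give
$$
\trdeg\Q\big(\lambda,u_n(z),v_n(z)\big)\ge2.
$$
So $u_n(z)$ and $v_n(z)$ do not both lie in $\mathbb K$. Hence at most one $\alpha\in\mathbb K$ satisfies $u_n(z)+\alpha v_n(z)\in\mathbb K$. This is the first assertion of the theorem.

Finally, let $z\in\Q_p$. Then $\Gamma_p(1/n)$, $u_n(z)$ and $v_n(z)$ lie in $\Q_p$. So ${\rm Gal}(\Qpb/\Q_p)$ preserves $\mathbb K$ and permutes the exceptional values of $\alpha$. There is at most one such value, so if it exists it is fixed and lies in $\Q_p$. \qed

\end{document}
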